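# Global exact controllability for pure gravity water waves: large data, general bottom topography and constant vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study space-periodic water waves without surface tension, in any dimension and over any Lipschitz bottom. We prove that any two states with the same volume can be joined exactly, in an arbitrarily short time, by an external pressure acting on an arbitrary open part of the free surface. The states need not be small, but they are assumed to be Gevrey of order less than 2. The result is nonlinear in nature, since the system linearized at rest is not exactly controllable. We also prove it for two-dimensional waves with constant vorticity, again over any bottom.

## 1. Introduction

The control of water waves was first studied for linear models (see [RR], and more recently [FLLP]). For the full system, Alazard, Baldi and Han-Kwan [ABH] showed that small two-dimensional gravity-capillary waves over a flat bottom are exactly controllable by a localized pressure. Zhu [Zh] treated higher dimensions under the geometric control condition, and Wan and Yang [WY] treated hydroelastic waves. Haus and Pasquali [HP] allowed an open and dense set of bottoms, or constant vorticity over a flat bottom. For stabilization in the latter setting, see [DZ].

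These controllability theorems concern small data, and they rely on the fact that short waves travel arbitrarily fast. Without surface tension the situation is reversed. The group velocity decays like $|\xi|^{-1/2}$, and short waves do not reach the control region in any given time. For nonlinear gravity waves, Alazard [Al1, Al2] proved observability and decay estimates for the energy. We are not aware of a published controllability theorem.

In this paper we prove that pure gravity waves are exactly controllable, globally and in any time. There is no geometric condition on the control region and no genericity condition on the bottom. The proof has three main steps.

1. Two opposite pressure impulses in the control region leave behind a quadratic impulse on the whole surface. By a Runge-type lemma, this can approximate any impulse, and global approximate controllability follows. Quadratic limits of this kind come from the Agrachev–Sarychev method [AS, DN], and appear for a body in a perfect fluid in [GKS]. Harmonic approximation is used in Lagrangian control in [GH].

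2. Since short waves stay with the fluid particles, we use Stokes drift to carry every surface particle through the control region. This follows the idea of Coron's return method [Co1]. We make the reference pressure nowhere differentiable in time on a short interval, which gives unique continuation. Irregular forcing is used in a similar way in [KNS].

3. Along such a trajectory we invert the linearized control problem and conclude by a Newton scheme. The Gevrey estimates in this step come from invariance under relabelling of the particles, by a variant of the parameter trick of [An, EPS].

*Structure of the paper.* The models are described in Secs. 1.1–1.2, and the results are stated in Sec. 2. Sec. 3 contains Gevrey estimates for the Dirichlet–Neumann operator, and Sec. 4 the Cauchy theory. The three steps above are carried out in Secs. 5, 6 and 7. The theorems are proved in Sec. 8, using the iteration of Appendix A.

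### 1.1. The irrotational model with general bottom topography

Let $d\ge1$, $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $g\in\mathbb R$ and $h>0$. Let $\beta:\mathbb T^d\to\mathbb R$ be Lipschitz, with $\beta<h$. An incompressible inviscid fluid occupies
$$D_\eta=\{(x,y)\in\mathbb T^d\times\mathbb R:\ -h+\beta(x)<y<\eta(x)\}.$$
We always require $\eta>-h+\beta$ on $\mathbb T^d$. Let $e_y$ be the vertical unit vector and $N=(-\nabla\eta,1)$.

We denote by $\mathcal H\psi\in H^1(D_\eta)$ the harmonic function equal to $\psi$ on the surface, with the variational Neumann condition on the bottom. The Dirichlet–Neumann operator is $G(\eta)\psi=N\cdot\nabla\mathcal H\psi|_{y=\eta}$. If the velocity is $\nabla\mathcal H\psi$ and the pressure on the surface is $-P_{ext}$, the Euler equations become (see [La])
$$\eta_t=G(\eta)\psi,\qquad \psi_t=Q(\eta,\psi)-g\eta+P_{ext},\tag{1.1}$$
where
$$Q(\eta,\psi)=-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.$$
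The mean of $\eta$ is conserved, and we normalize it to zero.

### 1.2. The case with constant vorticity or a current

A *background flow* is a time-independent vector field $U=(U^x,U^y)$ on $\{y>-h+\beta\}$ with the following properties. It is locally square integrable up to the bottom, divergence free and tangent to the bottom. If $d=1$ it has constant vorticity $\gamma$. If $d\ge2$ it is irrotational, and we set $\gamma=0$. Such a field is real analytic above the bottom.

Background flows exist for every bottom, vorticity and circulation: add to $(c-\gamma y,0)$ the gradient of the solution of a Neumann problem. When the velocity is $U+\nabla\mathcal H\psi$, Bernoulli's law gives
$$\begin{cases}\eta_t=G(\eta)\psi+U\cdot N,\\ \psi_t=Q(\eta,\psi)-g\eta-U^x\cdot\nabla\psi-\frac12|U|^2+\gamma\,\partial_x^{-1}\big(G(\eta)\psi+U\cdot N\big)+P_{ext}.\end{cases}\tag{1.2}$$
Here $U$ is evaluated on the surface and $\partial_x^{-1}$ is the primitive with zero mean. The mean of $\eta$ is again conserved. The system is invariant under adding a constant to $\psi$, and under the reversal
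$$(t,\psi,U,\gamma)\mapsto(-t,-\psi,-U,-\gamma).\tag{1.3}$$

## 2. Main results

Let $|\cdot|_j$ be the norm of $C^{j,1/2}(\mathbb T^d)$. For $\sigma>1$ and $\rho>0$, let $E^\sigma_\rho$ be the Banach space with norm
$$\|f\|_\rho=\sum_{k\in\mathbb N^d}\frac{\rho^{|k|}}{k!^\sigma}\,|\partial^kf|_2 .$$
The Gevrey class of order $\sigma$ is $\bigcup_\rho E^\sigma_\rho$. We use the same notation for tuples of functions.

**Theorem 1.** *Let $T>0$, let $\Omega\subset\mathbb T^d$ be open and non-empty, and let $1<\sigma_0<\sigma<2$. Let $(\eta_0,\psi_0)$ and $(\eta_f,\psi_f)$ be Gevrey of order $\sigma_0$, where $\eta_0$ and $\eta_f$ have zero mean and lie above the bottom. Then there exist $\rho>0$, $c\in\mathbb R$ and*
$$P_{ext}\in C([0,T];E^\sigma_\rho),\qquad \operatorname{supp}P_{ext}(t,\cdot)\subset\Omega\quad\forall t\in[0,T],$$
*such that (1.1) has a solution $(\eta,\psi)\in C^1([0,T];E^\sigma_\rho)$ with*
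$$(\eta,\psi)(0)=(\eta_0,\psi_0),\qquad(\eta,\psi)(T)=(\eta_f,\psi_f+c).$$
*It is the only solution with this pressure and initial datum which is $C^1$ with values in a Gevrey space of order less than 2.*

The constant $c$ does not affect the velocity, so the physical state is reached exactly.

**Remark 2.1.** The linear analogue of Theorem 1 is false. Over a flat bottom, the propagator at rest consists of Fourier multipliers which are holomorphic for $|\operatorname{Im}\xi|<c(1+|\operatorname{Re}\xi|)$ and grow at most like $e^{C|\xi|^{1/2}}$. Their kernels are analytic away from the origin. Hence every state of the linearized system which is reachable from rest is analytic outside $\overline\Omega$.

**Remark 2.2.** The Sobolev theory of (1.1) requires the Taylor sign condition $\partial_yp\le0$ on the surface, where $p$ is the fluid pressure. This condition says that surface particles have vertical acceleration at least $-g$. For a solution starting from rest with $g>0$, it forces $\eta(T)\ge-gT^2/2$.

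Global controllability in short time therefore requires leaving the Taylor regime. Perturbations may then grow like $e^{C|\xi|^{1/2}}$, which is why we work with Gevrey order less than 2. We make no claim for less regular data, and we do not estimate the size of the control.

**Theorem 2.** *Theorem 1 holds for the system (1.2), for every background flow $U$. In particular, it holds for two-dimensional waves with any constant vorticity over any Lipschitz bottom.*

Theorem 1 is the case $U=0$, and we prove the two theorems together.

## 3. The Dirichlet–Neumann operator

### 3.1. Gevrey spaces

Fix $\sigma\in(1,2)$. We call the spaces $E^{\sigma'}_\rho$ with $1<\sigma'<\sigma$ *steps*, and we denote their union by $\mathcal G$. We write $\mathcal G_c(\omega)$ for the elements of $\mathcal G$ with compact support in $\omega$. The space $E^{\sigma'}_\rho$ embeds compactly in $E^{\sigma'}_{\rho'}$ for $\rho'<\rho$, and in $E^{\sigma''}_R$ for all $\sigma''>\sigma'$ and all $R$.

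A sequence *converges in $\mathcal G$* if it converges in some step. For this it suffices that it be bounded in a step and converge in the sense of distributions. We give $\mathcal G$ the topology whose closed sets are the sets closed under such limits. Maps which preserve convergent sequences are then continuous.

Gevrey classes contain cut-off functions. They are stable under composition, inversion of diffeomorphisms and flows of vector fields, with uniform bounds [Ko1, Ko2]. In particular, composition and inversion are continuous in $\mathcal G$.

For a vector field $Y\in\mathcal G$ on $\mathbb T^d$, set
$$\|f\|_{\rho,Y}=\sum_{m\in\mathbb N,\ k\in\mathbb N^d}\frac{\rho^{|k|}}{(m!\,k!)^\sigma}\,|\partial^kY^mf|_2 .$$
This norm is finite on $\mathcal G$, it reduces to $\|f\|_\rho$ for $Y=0$, and
$$Yf=0\quad\Longrightarrow\quad\|f\|_{\rho,Y}=\|f\|_\rho.\tag{3.1}$$
In all estimates, $\rho$ and $\rho-\delta$ range over a fixed compact subinterval of $(0,\infty)$, with $\delta>0$. We write $\Lambda(\delta)$ for any function of the form $\exp(C\delta^{-C})$.

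### 3.2. Lagrangian variables

We parametrize the surface by $Z(\alpha)=(X(\alpha),\eta(X(\alpha)))$, where $X-\mathrm{id}$ is periodic and $\det\partial X>0$. Then $X$ is a diffeomorphism of $\mathbb T^d$. A *state* is a pair $u=(Z,\Psi)$, with $\Psi=\psi\circ X$. We still write $N$ for $N\circ X$, and we set
$$\mathcal V(Z)\Psi=(\nabla\mathcal H\psi)\circ Z,\qquad\mathcal N(Z)\Psi=N\cdot\mathcal V(Z)\Psi,\qquad\Pi\Psi=\int\Psi\det\partial X\,d\alpha,$$
$$W=\mathcal V(Z)\Psi,\qquad B=e_y\cdot W.$$
If the labels $\alpha$ follow the fluid particles and $P=P_{ext}\circ X$, then (1.2) is equivalent to
$$u_t=\mathcal F(u)+(0,P),\qquad\mathcal F(u)=\big(W,\tfrac12|W|^2\big)+\mathcal L(u),\tag{3.2}$$
where
$$\mathcal L(u)=\Big(U(Z),\ -gZ^y-\tfrac12|U(Z)|^2+\gamma\big[\partial_x^{-1}(G(\eta)\psi+U\cdot N)\big]\circ X\Big).$$
The first component of $\mathcal L$ is independent of $\Psi$, and the second is affine in $\Psi$. A solution of (3.2) is *localized* if $X(t,\alpha)\in\Omega$ on the support of $P$.

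**Lemma 3.1.** *The operators $\mathcal V(Z),\mathcal N(Z):C^{2,1/2}\to C^{1,1/2}$ and $(\mathcal N+\Pi)^{-1}:C^{1,1/2}\to C^{2,1/2}$ depend analytically on $Z\in C^{2,1/2}$. The map $\mathcal L$ is analytic from $C^{2,1/2}$ to $C^{2,1/2}$. At a smooth state,*
$$dW(u)(\xi,\varphi)=\mathcal V(Z)w+M\xi,\qquad w=\varphi-W\cdot\xi,\quad M=(\nabla^2\mathcal H\psi)\circ Z.\tag{3.3}$$

*Proof.* Fix $Z_0$ and a closed collar $S$ of its surface which avoids the bottom. Choose a bounded linear extension $\mathrm{Ext}$, with values in $C^{2,1/2}$ fields supported in $S$, such that $(\mathrm{Ext}\,\xi)\circ Z_0=\xi$.

The pull-back $\phi$ of $\mathcal H\psi$ by $\mathrm{id}+\mathrm{Ext}(Z-Z_0)$ solves $\Delta\phi=R(Z)\phi$ in the fixed domain. Here $R(Z)$ is a second order operator whose $C^{0,1/2}$ coefficients are supported in $S$, are analytic in $Z$ and vanish at $Z_0$. By the Lax–Milgram theorem and the Schauder estimates, the mixed problem for $\Delta$ maps such sources, and $C^{2,1/2}$ surface data, boundedly to $C^{2,1/2}(S)$. A Neumann series gives the analyticity of $\mathcal V$ and $\mathcal N$.

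The same estimates for the Neumann problem show that $\mathcal N+\Pi$ is invertible. When $d=1$, the nonlocal term in $\mathcal L$ is a primitive of $N\cdot(W+U(Z))\,\partial_\alpha X\in C^{1,1/2}$, normalized by $\Pi$. This proves the claim on $\mathcal L$.

Finally, the Eulerian variation of $\mathcal H\psi$ is harmonic, satisfies the bottom condition and has trace $w$. This gives (3.3). ∎

### 3.3. Gevrey estimates

A map $F$ of a state, and possibly of further functions, is *equivariant* if $F(u\circ\Phi)=F(u)\circ\Phi$ for every smooth diffeomorphism $\Phi$ near the identity. All the maps of Lemma 3.1 are equivariant, since relabelling does not move the fluid domain.

A set of states is *bounded* for a norm if that norm of $(X-\mathrm{id},Z^y,\Psi)$ is bounded, and $\det\partial X$ and the depth are bounded away from zero.

**Lemma 3.2.** *The norm $\|\cdot\|_{\rho,Y}$ is an algebra norm, up to a constant. The following estimates hold uniformly on sets which are bounded for this norm.*

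*(i) If $F$ is equivariant and analytic from $C^{2,1/2}$ to $C^{1,1/2}$, then for each $n\ge0$*
$$\|d^nF(u)(v_1,\dots,v_n)\|_{\rho-\delta,Y}\le C\delta^{-\sigma}\prod_i\|v_i\|_{\rho,Y}.$$
*If $F$ is analytic with values in $C^{2,1/2}$, this holds with no loss of radius and without the factor $\delta^{-\sigma}$.*

*(ii) $\|\partial f\|_{\rho-\delta,Y}\le C\delta^{-\sigma}\|f\|_{\rho,Y}$ and $\|(\partial X)^{-1}\|_{\rho-\delta,Y}\le C\delta^{-\sigma}$.*

*(iii) $\|f\circ X\|_{\rho,Y}\le C\|f\|_R$ if $R$ is large enough.*

*Proof.* Let $\Phi_\tau(\alpha)=\exp(\tau_0Y)(\alpha+\tau')$, for $\tau=(\tau_0,\tau')\in\mathbb R^{1+d}$. The Taylor coefficients of $\tau\mapsto f\circ\Phi_\tau$ at $0$ are $f_\nu=\partial^kY^mf/\nu!$, where $\nu=(m,k)$. Thus
$$\|f\|_{\rho,Y}=\sum_\nu\varpi_\nu|f_\nu|_2,\qquad\varpi_\nu=\rho^{|k|}\,\nu!^{\,1-\sigma}.$$
The weight is submultiplicative, which gives the algebra property.

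Let $\nu_1,\dots,\nu_n$ be non-zero, and suppose that $n_l$ of them have non-zero $l$-th entry. Then
$$\frac{(\nu_1+\dots+\nu_n)!}{\nu_1!\cdots\nu_n!}\ge\prod_ln_l!\ge\frac{n!}{(d+1)^n},$$
and therefore
$$\varpi_{\nu_1+\dots+\nu_n}\le C^n\,n!^{\,1-\sigma}\,\varpi_{\nu_1}\cdots\varpi_{\nu_n}.\tag{3.4}$$

A bounded set is relatively compact in the domain of $F$. On it, the $n$-linear Taylor coefficient of $F$ has norm at most $C^{n+1}$. By equivariance, the formal series of $F(u)\circ\Phi_\tau$ is obtained by substituting the series of $u\circ\Phi_\tau-u$, which has no constant term, into that of $F$. By (3.4),
$$\sum_\nu\varpi_\nu|F(u)_\nu|_j\le\sum_{n\ge0}C^{n+1}n!^{\,1-\sigma}<\infty,$$
where $C^{j,1/2}$ is the target space. If $j=1$, we recover the missing derivative by shifting $k$ and using $\sup_n(n+1)^\sigma(1-\delta/\rho)^n\le C\delta^{-\sigma}$. Applying this to the equivariant map $(u,v_1,\dots,v_n)\mapsto d^nF(u)(v_1,\dots,v_n)$, and using homogeneity, proves (i).

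The same argument proves (ii), because
$$(\partial f)\circ\Phi_\tau=\partial(f\circ\Phi_\tau)(\partial\Phi_\tau)^{-1},\qquad(\partial X)^{-1}\circ\Phi_\tau=\partial\Phi_\tau\,\big(\partial(X\circ\Phi_\tau)\big)^{-1},$$
and $\Phi_\tau(\alpha)$ is Gevrey of order less than $\sigma$ in $(\tau,\alpha)$.

For (iii), expand $f$ at $X(\alpha)$. The coefficient of order $n$ is bounded by $C^{n+1}R^{-n}n!^{\,\sigma-1}\|f\|_R$. By (3.4), the resulting series is geometric. ∎

## 4. The Cauchy problem

To include impulses, we introduce an artificial time, as in [BR]:
$$\partial_su=\vartheta(s)\mathcal F(u)+(0,P(s)),\qquad0\le s\le S.\tag{4.1}$$
The control $(\vartheta,P)$ is piecewise continuous, with $0\le\vartheta\le1$ and with $P$ taking values in a step. Solutions are Lipschitz paths of states in a step. The physical time is $\int\vartheta\,ds$. An interval on which $\vartheta=0$ produces a *kick* $u\mapsto u+(0,\int P\,ds)$.

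**Lemma 4.1.** *Let $u$ be a path such that $u$ and $\partial_su$ are bounded for $\|\cdot\|_{\rho,Y}$. The equation $\partial_sv=\vartheta\,d\mathcal F(u)v+f$, with a datum at any time $s_0$, has a unique solution, and*
$$\sup_s\big(\|v\|_{\rho-\delta,Y}+\|\partial_sv\|_{\rho-\delta,Y}\big)\le\Lambda(\delta)\big(\|v(s_0)\|_{\rho,Y}+\sup_s\|f\|_{\rho,Y}\big).$$

*Proof.* Write $v=(\xi,\varphi)$ and use the good unknown $w$ of (3.3). The equation becomes
$$\begin{aligned}\partial_s\xi&=\vartheta\big(\mathcal V(Z)w+M\xi+d\mathcal L_1v\big)+f_1,\\ \partial_sw&=-\partial_sW\cdot\xi+\vartheta\big(d\mathcal L_2v-W\cdot d\mathcal L_1v\big)+f_2-W\cdot f_1.\end{aligned}\tag{4.2}$$
Note that $Me_j=dW(u)(e_j,W_j)$. By Lemma 3.2, at radii at most $\rho-\delta/3$ all the entries of this $2\times2$ system are bounded operators of norm at most $C\delta^{-C}$, except $\vartheta\mathcal V(Z)$. That entry costs $C\varepsilon^{-\sigma}$ for a loss $\varepsilon$ of radius.

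This entry maps the $w$-component to the $\xi$-component. It therefore never occurs twice in a row in a Picard iterate, so it occurs at most $(n+1)/2$ times in the $n$-th term. As in Ovsyannikov's method, we share a loss $\delta/3$ equally among these occurrences. The $n$-th term of the propagator is then bounded by
$$\frac{(C\delta^{-C})^n}{n!}\Big(\frac n\delta\Big)^{\sigma(n+1)/2}\le\frac{(C'\delta^{-C'})^{n+1}}{n!^{\,1-\sigma/2}}.$$
Since $\sigma<2$, the sum is at most $\Lambda(\delta)$. The same bound gives uniqueness. The estimate for $\partial_sv$ follows from the equation. ∎

**Proposition 4.2.** *(i) Let $\bar u$ solve (4.1) with control $(\bar\vartheta,\bar P)$, and let $u_n^{in}\to\bar u(0)$ in $\mathcal G$. Let $(\vartheta_n,P_n)$ be controls with $P_n$ bounded in a step, whose primitives converge uniformly to those of $(\bar\vartheta,\bar P)$. For large $n$ the corresponding solutions exist on $[0,S]$, and they converge to $\bar u$ in a step, uniformly in $s$.*

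*(ii) Solutions of (4.1) are determined by their initial data. This remains true if $P(s)$ is replaced by $P_{ext}(s)\circ X$, with $P_{ext}$ bounded in a step.*

*Proof.* We use Lemmas 3.2 and 4.1 with $Y=0$, and with $\sigma$ replaced by an order $\sigma'<\sigma$ larger than those of all the given functions.

(i) Set
$$u_n^0(s)=u_n^{in}+\int_0^s\big(\vartheta_n\mathcal F(\bar u)+(0,P_n)\big)\,ds'.$$
These paths are uniformly Lipschitz and converge uniformly to $\bar u$ in $E^{\sigma'}_3$. Their residual in (4.1) is $\vartheta_n(\mathcal F(\bar u)-\mathcal F(u_n^0))$, which tends to zero uniformly in $E_2^{\sigma'}$.

Apply Theorem A.1, with $\rho_0=1$, to the residual of $u_n^0+v$, where $v$ is Lipschitz and $v(0)=0$. Its hypotheses hold uniformly in $n$, by Lemmas 3.2 and 4.1.

(ii) The difference $v$ of two solutions solves the linearized equation with a quadratic source. By Lemma 3.2 (iii), a term $P_{ext}\circ X$ only adds a bounded entry to (4.2). Taking suprema over $[0,s]$, we get
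$$\|v\|_{\rho-\delta}\le\Lambda(\delta)\|v\|_\rho^2.$$
For small $s$ the norm of $v$ is small, and iterating this inequality as in Appendix A gives $v=0$. The argument can be restarted at any time. ∎

Taking $\bar\vartheta=0$ and $\bar P=0$ in (i) gives local existence for (3.2). Moreover, for a fixed control, the solution map is defined on an open set of states and is continuous.

## 5. Approximate controllability

We first prove a Runge property in $\mathcal G$, using the duality argument of Lax [Lx].

**Lemma 5.1.** *Let $Z\in\mathcal G$ and let $\omega\subset\mathbb T^d$ be open and non-empty. The set $\{\mathcal N(Z)f+f':f,f'\in\mathcal G_c(\omega)\}$ is dense in $\mathcal G$.*

*Proof.* After relabelling, we may assume $X=\mathrm{id}$. Fix $q\in\mathcal G$, and let $\sigma'<\sigma$ be a Gevrey order for $q$ and $\eta$. For $F\in L^2(D_\eta)$, let $\phi_F$ solve $\Delta\phi_F=F$, with zero trace on the surface and the Neumann condition on the bottom. Writing $\partial_N=N\cdot\nabla$, Green's formula gives
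$$\int_{\mathbb T^d}f\,\partial_N\phi_F\,dx=\int_{D_\eta}F\,\mathcal Hf.\tag{5.1}$$

**Step 1: a regularity estimate.** In the variables $x$ and $z=y-\eta(x)$, the Laplacian is $\operatorname{div}(\mathsf a(x)\nabla)$, with $\mathsf a$ Gevrey of order $\sigma'$. Let $O\subset\mathbb T^d$ be open, and suppose that on $O\times(-z_0,0)$
$$\operatorname{div}(\mathsf a\nabla\phi)=\partial_z\big(q(x)H(z)\big),\qquad\phi|_{z=0}=0,$$
with $H$ smooth. Take a cut-off $0\le\chi\le1$ supported in $O\times(-z_0,0]$, and set
$$n_{-1}=\|\phi\|_{L^2},\qquad n_m=\max_{|k|=m}\|\chi^{m+1}\nabla\partial_x^k\phi\|_{L^2}.$$
Testing the differentiated equation against $\chi^{2m+2}\partial_x^k\phi$ gives
$$n_m\le C(m+1)n_{m-1}+\sum_{l=1}^m\binom mlC^{l+1}l!^{\sigma'}n_{m-l}+C^{m+1}m!^{\sigma'}\|H\|_\infty.$$
By induction, $n_m\le C_1^{m+1}m!^{\sigma'}(\|\phi\|_{L^2}+\|H\|_\infty)$.

The field $\mathsf a\nabla\phi-qHe_z$ and its $x$-derivatives are divergence free, so their normal traces are controlled in $H^{-1/2}_{loc}$ by their $L^2$ norms. Hence $\partial_N\phi$ satisfies Gevrey bounds of order $\sigma'$ on compact subsets of $O$, proportional to $\|\phi\|_{L^2}+\|H\|_\infty$.

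**Step 2: interior sources.** Let $H_\varepsilon$ increase smoothly from $0$ to $1$ on $[-2\varepsilon,-\varepsilon]$, and let $F_\varepsilon=qH_\varepsilon'$. The functions $\phi_{F_\varepsilon}$ are bounded in $H^1$. By Step 1, $\partial_N\phi_{F_\varepsilon}$ is bounded in a step. By (5.1) it tends to $q$ as a distribution, and hence in $\mathcal G$. It remains to approximate $\partial_N\phi_{F_\varepsilon}$ for fixed $\varepsilon$.

**Step 3: surface sources.** Take a ball $\omega'\Subset\omega$ and set $S=\{x\notin\overline{\omega'},\ -\varepsilon<z<0\}$. Let $\mu\in L^2(S)$, extended by zero, be orthogonal to $\mathcal Hf$ for all $f\in\mathcal G_c(\omega')$.

By (5.1), $\phi_\mu$ has zero Cauchy data on the surface over $\omega'$. It is harmonic in the connected set $D_\eta\setminus\overline S$, so it vanishes there. Therefore
$$\int\mu\,\phi_{F_\varepsilon}=\int F_\varepsilon\,\phi_\mu=0.$$
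It follows that $\mathcal Hf_n\to\phi_{F_\varepsilon}$ in $L^2(S)$ for some $f_n\in\mathcal G_c(\omega')$.

Let $\chi\in\mathcal G_c(\omega)$ equal $1$ near $\overline{\omega'}$. Step 1 with $H=0$ shows that $(1-\chi)(\mathcal Nf_n-\partial_N\phi_{F_\varepsilon})\to0$ in $\mathcal G$. The remaining part of the difference belongs to $\mathcal G_c(\omega)$. ∎

**Proposition 5.2.** *Let $u^\sharp$ solve (3.2) on $[0,T]$, with a continuous pressure $P^\sharp$ of arbitrary support, both taking values in a step. Let $u^{in}\in\mathcal G$ have the same component $Z$ as $u^\sharp(0)$. Let $O$ be an open set of states which is invariant under adding constants to $\Psi$, and which contains a state with the same component $Z$ as $u^\sharp(T)$.*

*Then some localized solution starting at $u^{in}$ belongs to $O$ at time $T$. Its pressure is continuous with values in a step, and vanishes at $t=0$ and $t=T$.*

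*Proof.* For an open interval $J\subset(0,\infty)$, consider the states reached from $u^{in}$ at a time in $J$ by such localized solutions, with arbitrary constants added to $\Psi$. Let $\mathcal A(J)$ be the closure of this set. By Proposition 4.2, the free evolution for a time $\tau$ maps $\mathcal A(J)$ into $\mathcal A(J+\tau)$ wherever it is defined.

**Step 1: localized kicks.** Let $u\in\mathcal A(J)$ and $X(\operatorname{supp}f)\subset\Omega$. We claim that $u+(0,f)\in\mathcal A(J)$.

The support condition is open, so we may assume that $u$ is actually reached. Apply the pressure $\tau^{-1}\lambda(t/\tau)f$, where $\lambda\in C_c^\infty(0,1)$ has integral $1$. In the variable $s=t/\tau$ this is (4.1) with control $(\tau,\lambda f)$. As $\tau\to0$, Proposition 4.2 shows that the solution is localized and that its endpoint tends to $u+(0,f)$.

**Step 2: quadratic kicks.** Let $u=(Z,\Psi)$ be reached at a time in $J$, and let $f$ be as in Step 1. We kick by $af$, let the fluid evolve freely for a time $a^{-2}$, and kick by $-af$.

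During the free evolution, divide the potential by $a$ and set $s=a^2t$. The rescaled state $\tilde u$ solves
$$\partial_s\tilde u=a^{-1}\Big[\big(\tilde W,\tfrac12|\tilde W|^2\big)+\mathcal L^a(\tilde u)\Big],\qquad\tilde u(0)=(Z,f+a^{-1}\Psi),$$
where $\mathcal L^a(\tilde u)=\big(a^{-1}U(\tilde Z),\,a^{-2}\mathcal L_2(\tilde Z,a\tilde\Psi)\big)$. Since $\mathcal L_2$ is affine in the potential, $\mathcal L^a$ and its differentials are $O(a^{-1})$.

The proof of Proposition 4.2 (i), with $\bar\vartheta=0$, therefore applies uniformly in $a$. For large $a$ the solution exists on $[0,1]$, and it tends uniformly to $(Z,f)$. Integrating its second equation gives
$$a\tilde\Psi(1)-af\longrightarrow\Psi+\tfrac12|\mathcal V(Z)f|^2.$$
By Step 1, it follows that $u+(0,\frac12|\mathcal V(Z)f|^2)\in\mathcal A(J)$.

**Step 3: arbitrary kicks.** Keep the same $u$. Choose a non-empty open set $\omega\Subset X^{-1}(\Omega)$, and $\chi\in\mathcal G_c(X^{-1}(\Omega))$ equal to $1$ on $\omega$. Set
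$$\mathcal Q(q)=(1-\chi)\frac{q^2}{2|N|^2}.$$
If $f,f'\in\mathcal G_c(\omega)$, then $\mathcal Vf$ is normal to the surface outside $\omega$. Hence
$$\mathcal Q(\mathcal Nf+f')=\tfrac12|\mathcal Vf|^2-\tfrac12\chi|\mathcal Vf|^2.$$
By Steps 1–2 and Lemma 5.1, $u+(0,\mathcal Q(q))\in\mathcal A(J)$ for every $q\in\mathcal G$.

Given $\theta\in\mathcal G$, choose a constant $c$ with $\theta+c>0$, and take $q=|N|\sqrt{2(\theta+c)}$. Then $\theta=\mathcal Q(q)+\chi(\theta+c)-c$, so $u+(0,\theta)\in\mathcal A(J)$. Passing to the closure, $\mathcal A(J)$ is invariant under all kicks.

**Step 4: conclusion.** For $T'<T$, the path $u^\sharp(s/2)$ solves (4.1) on $[0,2T']$ with control $(\frac12,\frac12P^\sharp(s/2))$. Approximate this control by alternating $(1,0)$ and $(0,P^\sharp(s/2))$ on intervals of length $T'/n$. This alternates free evolutions and kicks. By Step 3 and Proposition 4.2,
$$u^\sharp(T')+(0,\theta)\in\mathcal A((T',T))\qquad\forall\theta\in\mathcal G.$$

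Choose $\theta$ with $u^\sharp(T)+(0,\theta)\in O$. Let $O'$ be the open set of states whose free evolution stays in $O$ during $[0,\varepsilon]$. If $\varepsilon$ is small, and $T'>T-\varepsilon$ is close to $T$, then $u^\sharp(T')+(0,\theta)\in O'$. So we can reach $O'$ at a time in $(T',T)$, and then evolve freely until time $T$. ∎

**Remark 5.3.** Any smooth path $\eta(t)$ in a step, with zero mean and above the bottom, gives a solution $u^\sharp$ as in Proposition 5.2. Indeed, the first equation of (1.2) determines $\psi$ through $(\mathcal N+\Pi)^{-1}$, the second defines the pressure, and $X$ is the flow of the horizontal surface velocity. In particular, we can take the segment joining any two such surfaces.

## 6. The reference trajectory

We say that a solution is *sweeping* if for every label $\alpha$ there is an interior time $t$ with $X(t,\alpha)\in\Omega$.

**Lemma 6.1.** *From any state in $\mathcal G$ whose surface has zero mean, there is a localized sweeping solution, with values in a step, of arbitrarily short duration.*

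*Proof.* **Step 1: Stokes drift.** Assume first that $U=0$. Let $\theta_1,\dots,\theta_{2d}$ be the functions $\cos Kx_j$ and $\sin Kx_j$, and let $\eta_\lambda=\sum\lambda_i\theta_i$ for small $\lambda$. Let $V_i(\lambda,x)$ be the horizontal surface velocity associated with $\psi_i=G(\eta_\lambda)^{-1}\theta_i$. When $\lambda$ varies, the surface particles satisfy $\dot x=\sum\dot\lambda_iV_i$. Their motion is thus generated by the fields $\partial_{\lambda_i}+V_i\cdot\nabla$.

Consider the pair $\theta_1=\cos Kx_j$, $\theta_2=\sin Kx_j$. At $\lambda=0$, the shape derivative formula [La, Ch. 3] reads
$$dG(0)[\theta_1]\psi_2=-G(0)(\theta_1\theta_2)-\operatorname{div}(\theta_1\nabla\psi_2).$$
Hence the bracket of the two fields at $\lambda=0$ is
$$\nabla G(0)^{-1}\operatorname{div}(\theta_1\nabla\psi_2-\theta_2\nabla\psi_1)+\theta_1\nabla\theta_2-\theta_2\nabla\theta_1+[\nabla\psi_1,\nabla\psi_2].$$
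Since $G(0)-|D|$ is smoothing, $\psi_i=K^{-1}\theta_i+O(K^{-\infty})$ in $C^\infty$. The bracket therefore equals $2Ke_j+o(1)$ as $K\to\infty$.

Fix $K$ large. The fields and their brackets then span the tangent space of $\{|\lambda|<\varepsilon\}\times\mathbb T^d$ for small $\varepsilon$. By the Chow–Rashevskii theorem [Co2, Ch. 3], any two points of this connected manifold are joined by finitely many integral curves of the fields, travelled in either direction.

So each $x$ has a neighbourhood which is carried into $\Omega$ by some path $\lambda(t)$ starting at $0$. Retracing the path returns all the particles to their places. By compactness, finitely many such round trips take every particle through $\Omega$.

**Step 2: unrestricted pressure.** Precede these trips by the segment from the initial surface to $\eta=0$. Reparametrize the whole path smoothly, and run it in a short time $\varepsilon$. For $U=0$ the particle paths do not depend on the parametrization. A background flow adds a bounded velocity, which changes them by $O(\varepsilon)$.

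By Remark 5.3 we obtain a solution $u^\sharp$, times $0=t_0<t_1<\dots<t_n<\varepsilon$, and compact sets $\Gamma_1,\dots,\Gamma_n$ covering $\mathbb T^d$, such that $X^\sharp(t_i,\Gamma_i)\subset\Omega$.

**Step 3: localization.** Let $O_n=\{u:X(\Gamma_n)\subset\Omega\}$. Suppose that $O_i\ni u^\sharp(t_i)$ has been defined, with $i\ge2$. Proposition 5.2 gives a pressure $P(t,\alpha)$ steering $u^\sharp(t_{i-1})$ into $O_i$.

Let $O_{i-1}$ consist of the states with $X(\Gamma_{i-1})\subset\Omega$ which this same pressure steers into $O_i$ along a localized solution. This set is open by Proposition 4.2, and it is invariant under adding constants to $\Psi$.

Finally, steer the given state into $O_1$, apply these pressures in turn, and end with a short free evolution. ∎

We now fix the reference trajectory. Let $u_0$ be the initial state of Theorem 2, with $X=\mathrm{id}$. Choose a ball $\omega\Subset\Omega$ and a non-zero function $f_0\ge0$ in $\mathcal G_c(\omega)$. On a short interval $[0,\tau]$ apply the pressure
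$$\bar P(t,\alpha)=\varrho(t)f_0(\alpha),\tag{6.1}$$
where $\varrho$ is continuous and *nowhere differentiable*, $|\varrho|\le1$ and $\varrho(\tau)=0$. We take $\tau$ so small that the particles with labels in $\overline\omega$ stay in $\Omega$. Then we continue by Lemma 6.1. This gives a localized sweeping solution $(\bar u,\bar P)$ on $[0,T_1]$, with $T_1<T$.

By compactness, there are closed intervals $I_i\subset(0,T_1)$ of positive length and cut-offs $\varphi_i,\chi_i\in\mathcal G$, for $1\le i\le n$, such that:

- the interiors of the sets $\{\varphi_i=1\}$ cover $\mathbb T^d$;
- $\chi_i=1$ near $\operatorname{supp}\varphi_i$;
- $\bar X(t,\alpha)\in\Omega$ on $I_i\times\operatorname{supp}\chi_i$.

Set
$$\mathcal Z=\operatorname{supp}\bar P\ \cup\ ([0,\tau]\times\overline\omega)\ \cup\ \bigcup_i(I_i\times\operatorname{supp}\chi_i).$$
This is a compact subset of $[0,T_1)\times\mathbb T^d$. Every solution close to $\bar u$ whose pressure is supported in $\mathcal Z$ is localized.

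## 7. Controllability of the linearized system

### 7.1. Reduction

Let $\mathcal Y_i=\{\varphi_i\partial_j:1\le j\le d\}$ and $\mathcal Y=\bigcup_i\mathcal Y_i$. Let $E^*_\rho$ be the Banach space with norm
$$\|f\|^*_\rho=\sum_{Y\in\mathcal Y}\|f\|_{\rho,Y}.$$
The covering property gives $\|\partial_j^mf\|_\infty\le m!^\sigma\|f\|^*_\rho$ for every $\rho$. Hence $|\hat f(k)|\le Ce^{-c|k|^{1/\sigma}}\|f\|^*_\rho$, with $c$ and $C$ independent of $\rho$. We can therefore fix $\rho_0>0$ so small that
$$\|f\|_{3\rho_0}\le C\|f\|^*_\rho\qquad\forall\rho>0.\tag{7.1}$$
We denote by $\mathcal B$ the space of pairs of functions in $E^\sigma_{2\rho_0}$.

For a state $u$, define
$$\pi(\xi,\varphi)=(N\cdot\xi,\ \varphi-W\cdot\xi),\qquad\iota(\zeta,w)=(\zeta e_y,\ w+B\zeta).$$
Then $\pi\iota=\mathrm{id}$. Since $\partial\Psi=W\cdot\partial Z$, the kernel of $\pi$ consists of the infinitesimal relabellings $b\cdot\partial u$, where $b=(\partial X)^{-1}\xi^x$.

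Along any $C^1$ path $u(t)$, (4.2) gives $\pi(\partial_t-d\mathcal F(u))\iota=\partial_t-A(t)$, with
$$A(\zeta,w)=\big(\mathcal N(Z)w+R_0\zeta,\ -(\partial_tB)\zeta+R_1\zeta+R_2w\big).\tag{7.2}$$
The operators $R_j$ depend smoothly on $u(t)$, and are bounded in the same sense as the entries of (4.2). Moreover, $R_2=\partial_\Psi\mathcal L_2$ depends only on $Z$. The proof of Lemma 4.1 applies to (7.2), so its propagator $\mathcal U(t,t')$ satisfies the same estimate. We set
$$\mathcal Sf=\int_0^{T_1}\mathcal U(T_1,t)f(t)\,dt,\qquad z_*=\mathcal U(T_1,0)\big(1,-B(0)\big).$$
The vector $z_*$ is the response to raising the initial surface. It compensates for the conservation of volume, and it will be eliminated in Sec. 8.

### 7.2. Unique continuation

**Lemma 7.1.** *For $u=\bar u$, the vectors $z_*$ and $\mathcal S(0,\lambda(t)f)$, with $\lambda\in C_c(0,\tau)$ and $f\in\mathcal G_c(\omega)$, span a dense subspace of $\mathcal B$.*

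*Proof.* Let $\ell\in\mathcal B'$ annihilate these vectors. Define continuous functionals on $\mathcal G\times\mathcal G$ by
$$\ell_t=(\ell^1_t,\ell^2_t)=\ell\circ\mathcal U(T_1,t).$$
If $z(t)$ is $C^1$ with values in a step, then $\ell_t(z(t))$ is $C^1$, with derivative $\ell_t(z'-Az)$.

On $[0,\tau]$, (6.1) gives
$$\partial_tB=dB(\bar u)\mathcal F(\bar u)+\varrho\,m,\qquad m=e_y\cdot\mathcal V(\bar Z)f_0.$$
Thus $A(\zeta,w)=A_0(\zeta,w)-\varrho\,(0,m\zeta)$, where $A_0$ and $m$ are $C^1$ in time. By the maximum principle and Hopf's lemma, $m<0$ outside $\operatorname{supp}f_0$.

Let $f\in\mathcal G_c(\omega)$, so that $\ell_t(0,f)=0$ on $[0,\tau]$. Differentiating gives $\ell_t(z)=0$, where $z=(\mathcal Nf,R_2f)$. This $z$ depends only on $\bar Z$. Since $\partial_t\bar Z=\mathcal F_1(\bar u)$, it is $C^2$ in time. Differentiating again,
$$\ell_t(z'-A_0z)+\varrho(t)\,\ell_t^2(m\,\mathcal Nf)=0.$$
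Both $\ell_t(z'-A_0z)$ and $\ell^2_t(m\,\mathcal Nf)$ are $C^1$, while $\varrho$ is nowhere differentiable. Therefore $\ell_t^2(m\,\mathcal Nf)=0$ on $[0,\tau]$.

Since $\ell_t^2$ also vanishes on $\mathcal G_c(\omega)$, Lemma 5.1 shows that it vanishes on $m\mathcal G+\mathcal G_c(\omega)=\mathcal G$. Differentiating $\ell_t(0,q)=0$ now gives $\ell^1_t(\mathcal Nq)=0$ for all $q\in\mathcal G$. In addition, $\ell^1_0(1)=\ell(z_*)=0$. As $\mathcal N+\Pi$ is invertible on $\mathcal G$, we get $\ell_0=0$.

Finally, $\mathcal U(T_1,0)$ is a bijection of $\mathcal G\times\mathcal G$, and this space is dense in $\mathcal B$ by Fejér approximation. Hence $\ell=0$. ∎

### 7.3. A right inverse

**Proposition 7.2.** *There is $\varepsilon_0>0$ with the following property. Let $\rho_0\le\rho\le2\rho_0$, $0<\delta\le\rho_0/2$ and $\|u-\bar u\|_{C^1([0,T_1];E^*_\rho)}\le\varepsilon_0$. For every pair $z\in E^*_\rho$ there are $e\in\mathbb R$ and $p\in C([0,T_1];E^*_{\rho-\delta})$, supported in $\mathcal Z$, such that*
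$$\mathcal S(0,p)+ez_*=z,\qquad|e|+\sup_t\|p\|^*_{\rho-\delta}\le\Lambda(\delta)\|z\|^*_\rho.$$

*Proof.* **Step 1: one passage through the control region.** Let $(\zeta,w)(t)=\mathcal U(t,T_1)z$ and $q=(\mathcal N+\Pi)^{-1}\zeta$. Let $\lambda(t)$ be smooth, equal to $0$ before $I_i$ and to $1$ after $I_i$. The path $(\lambda\zeta,\ \lambda w+\lambda'q)$ goes from $0$ to $z$. Applying $\partial_t-A$ to it gives $(\mu_i[z],p_i[z])$, where
$$\mu_i[z]=\lambda'\,\Pi q,\qquad p_i[z]=\lambda'w+\partial_t(\lambda'q)-\lambda'R_2q.$$
Both are supported in $I_i$, and $\mu_i[z]$ does not depend on $\alpha$. Consequently
$$\mathcal S(0,\chi_ip_i[z])=z-K_iz,\qquad K_iz:=\mathcal S\big(\mu_i[z],\,(1-\chi_i)p_i[z]\big).$$

By Lemmas 3.2 and 4.1, for every $Y\in\mathcal Y\cup\{0\}$,
$$\|K_iz\|_{\rho-\delta,Y}+\sup_t\|(\mu_i[z],p_i[z])\|_{\rho-\delta,Y}\le\Lambda(\delta)\|z\|_{\rho,Y}.\tag{7.3}$$
If $Y\in\mathcal Y_i$, then $Y$ annihilates the source defining $K_iz$. So (3.1) gives the better estimate
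$$\|K_iz\|_{\rho-\delta,Y}\le\Lambda(\delta)\|z\|_\rho,\qquad Y\in\mathcal Y_i.\tag{7.4}$$

**Step 2: all passages.** Set
$$K=K_n\cdots K_1,\qquad\mathcal Pz=\sum_i\chi_i\,p_i[K_{i-1}\cdots K_1z].$$
The sum telescopes, and $\mathcal S(0,\mathcal Pz)=z-Kz$.

For $Y\in\mathcal Y_i$, estimate $K_1,\dots,K_{i-1}$ by (7.3) with the zero field, $K_i$ by (7.4), and the remaining factors by (7.3) with $Y$. Sharing the loss of radius among the factors, we obtain
$$\|Kz\|^*_{\rho-\delta}\le\Lambda(\delta)\|z\|_\rho.\tag{7.5}$$
By (7.1), $K$ maps $\mathcal B$ into $E^\sigma_{3\rho_0}$, with a bound uniform in $u$. In particular, it is compact on $\mathcal B$.

Duhamel's formula and Lemma 3.2 also give
$$\|(K(u)-K(\bar u))z\|_{\rho_0/2}\le C\varepsilon_0\|z\|_{\mathcal B}.$$
By interpolation between the two radii, $K(u)\to K(\bar u)$ in the operator norm of $\mathcal B$ as $\varepsilon_0\to0$.

**Step 3: the finite-dimensional defect.** The range of $I-K(\bar u)$ is closed and has finite codimension in $\mathcal B$. By Lemma 7.1 there are finitely many controls $q_l=\lambda_l(t)f_l$, of the type considered there, such that the map
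$$(z',e,c)\mapsto(I-K)z'+ez_*+\sum_lc_l\,\mathcal S(0,q_l)$$
is onto $\mathcal B$ for $u=\bar u$. If $\varepsilon_0$ is small, it is onto for all the paths $u$ considered, with a uniformly bounded right inverse.

Given $z\in E^*_\rho$, choose a preimage. By (7.1), it can be chosen with
$$\|z'\|_{\mathcal B}+|e|+|c|\le C\|z\|^*_\rho.$$
We have $z'=z+Kz'-ez_*-\sum_lc_l\mathcal S(0,q_l)$ and $\|z'\|_\rho\le\|z'\|_{\mathcal B}$. Hence (7.5) yields
$$\|z'\|^*_{\rho-\delta/2}\le\Lambda(\delta)\|z\|_\rho^*.$$
By (7.3), the control $p=\mathcal Pz'+\sum_lc_lq_l$ has the required properties. ∎

## 8. Proof of Theorems 1 and 2

Let $(\bar\eta,\bar\psi)$ be the Eulerian state corresponding to $\bar u(T_1)$.

**Proposition 8.1.** *There are $R,\varepsilon>0$ with the following property. If $\eta_1$ has zero mean and $\|(\eta_1,\psi_1)-(\bar\eta,\bar\psi)\|_R<\varepsilon$, then a localized solution in $C^1([0,T_1];E^*_{\rho_0})$, with continuous pressure supported in $\mathcal Z$, joins $(\eta_0,\psi_0)$ to $(\eta_1,\psi_1)$.*

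*Proof.* We apply Theorem A.1 to the unknown $(u-\bar u,P-\bar P)$. The space $\mathbb X_\rho$ consists of the pairs in
$$C^1([0,T_1];E^*_\rho)\times C([0,T_1];E^*_\rho)$$
whose first entry is a real multiple of $(e_y,0)$ at $t=0$, and whose second entry is supported in $\mathcal Z$. We take $\mathbb Y_\rho=C([0,T_1];E^*_\rho)\times E^*_\rho$ and $\mathcal E=(r,\Gamma)$, where
$$r=u_t-\mathcal F(u)-(0,P),\qquad\Gamma=\big(Z^y-\eta_1\circ X,\ \Psi-\psi_1\circ X\big)\big|_{t=T_1}.$$
For $R$ large, Lemma 3.2 gives hypothesis (a) of Theorem A.1, uniformly in the target. It also shows that $\mathcal E=O(\varepsilon)$ at $(\bar u,\bar P)$.

To check (b), we look for a correction of the form
$$v=\iota(\zeta,w)+b\cdot\partial u,\qquad\dot P=p+b\cdot\partial P.$$
Equivariance gives $d\mathcal F(u)(b\cdot\partial u)=b\cdot\partial\mathcal F(u)$. Hence
$$\begin{aligned}dr(v,\dot P)&=b\cdot\partial r+b_t\cdot\partial u+(\partial_t-d\mathcal F(u))\iota(\zeta,w)-(0,p),\\ d\Gamma(v)&=b(T_1)\cdot\partial\Gamma+(\zeta,\ w+B\zeta)(T_1).\end{aligned}$$
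By Proposition 7.2 we can choose $e$ and $p$ so that
$$(\partial_t-A)(\zeta,w)=(0,p)-\pi r,$$
$$(\zeta,w)(0)=e\,(1,-B(0)),\qquad(\zeta,\ w+B\zeta)(T_1)=-\Gamma.$$
Then $r+(\partial_t-d\mathcal F(u))\iota(\zeta,w)-(0,p)$ lies in the kernel of $\pi$. We write it as $-b_t\cdot\partial u$, which determines $b$ once we impose $b(0)=0$.

With these choices, $v(0)=e\,(e_y,0)$, the function $\dot P$ is supported in $\mathcal Z$, and
$$\mathcal E+d\mathcal E(v,\dot P)=\big(b\cdot\partial r,\ b(T_1)\cdot\partial\Gamma\big).$$
By Lemmas 3.2 and 4.1 and Proposition 7.2, the norms of $v$, $\dot P$ and $b$ at radius $\rho-\delta$ are at most $\Lambda(\delta)\|\mathcal E\|_\rho$. The right-hand side is therefore quadratic in $\mathcal E$, which is hypothesis (b).

For small $\varepsilon$, Theorem A.1 gives a solution close to $\bar u$, hence localized. It joins $(\eta_0+e,\psi_0)$ to $(\eta_1,\psi_1)$, for some constant $e$. Conservation of the mean of $\eta$ forces $e=0$. ∎

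*Proof of Theorems 1 and 2.* The ball in Proposition 8.1 intersects $\mathcal G$ in an open set, and the passage from Lagrangian to Eulerian variables is continuous in $\mathcal G$.

Apply Proposition 5.2 to the system reversed by (1.3), starting from $(\eta_f,-\psi_f)$. As the path of surfaces in Remark 5.3, take the segment from $\eta_f$ to $\bar\eta$, travelled in time $T-T_1$. Reversing time again, we obtain a localized solution on $[T_1,T]$. It starts at some $(\eta_1,\psi_1)$ in the ball, with $\eta_1$ of zero mean, and it ends at $(\eta_f,\psi_f+c)$.

Proposition 8.1 joins $(\eta_0,\psi_0)$ to this same state on $[0,T_1]$. Both pressures vanish at $T_1$, so we can concatenate the two solutions in Eulerian variables. Composition with $X^{-1}$ preserves the Gevrey order $\sigma$, which gives the stated regularity for small $\rho$.

Uniqueness follows from Proposition 4.2 (ii), applied with a larger $\sigma<2$. ∎

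## Appendix A. A Nash–Moser theorem

The following is a Newton scheme with an approximate right inverse, as in Zehnder [Ze], adapted to exponential losses. Let $\mathbb X_\rho$ and $\mathbb Y_\rho$, for $\rho_0\le\rho\le2\rho_0$, be decreasing families of Banach spaces whose norms are non-decreasing in $\rho$.

**Theorem A.1.** *Suppose that $\mathcal E$ is $C^1$ from the ball $\|x\|_\rho\le\varepsilon_0$ of $\mathbb X_\rho$ to $\mathbb Y_{\rho-\delta}$, whenever $\rho-\delta\ge\rho_0$ and $0<\delta\le\rho_0/2$. Assume the following on these balls.*

*(a) $\|\mathcal E(x+v)-\mathcal E(x)-d\mathcal E(x)v\|_{\rho-\delta}\le\Lambda(\delta)\|v\|_\rho^2$.*

*(b) If $\mathcal E(x)\in\mathbb Y_\rho$, there is $v$ such that*
$$\|v\|_{\rho-\delta}\le\Lambda(\delta)\|\mathcal E(x)\|_\rho,\qquad\|\mathcal E(x)+d\mathcal E(x)v\|_{\rho-2\delta}\le\Lambda(\delta)\|\mathcal E(x)\|_\rho^2,$$
*provided $\rho-2\delta\ge\rho_0$.*

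*If $\|\mathcal E(0)\|_{2\rho_0}$ is small enough, then $\mathcal E$ has a zero $x$ with $\|x\|_{\rho_0}\le C\|\mathcal E(0)\|_{2\rho_0}$. The threshold and $C$ depend only on $\rho_0$, $\varepsilon_0$ and $\Lambda$.*

*Proof.* Let
$$\delta_n=\frac{\rho_0}{4(n+1)^2},\qquad r_0=2\rho_0,\qquad r_{n+1}=r_n-2\delta_n.$$
Then $r_n$ decreases to a limit $r_\infty>\rho_0$. Starting from $x_0=0$, set $x_{n+1}=x_n+v_n$, with $v_n$ given by (b), and let $\epsilon_n=\|\mathcal E(x_n)\|_{r_n}$.

As long as the iterates remain in the balls, $\epsilon_{n+1}\le2\Lambda(\delta_n)^3\epsilon_n^2$. Since $\log\Lambda(\delta_n)$ grows polynomially in $n$,
$$\epsilon_n\le(C_1\epsilon_0)^{2^n},\qquad C_1=\prod_{j\ge0}\big(2\Lambda(\delta_j)^3\big)^{2^{-j-1}}<\infty.$$
For small $\epsilon_0$ we get $\sum_n\Lambda(\delta_n)\epsilon_n\le C\epsilon_0<\varepsilon_0$. By induction the iterates remain in the balls, and they converge in $\mathbb X_{r_\infty}$ to a zero of $\mathcal E$. ∎
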